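\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\Alt}{\mathfrak{A}}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\eps}{\varepsilon}

\title[Noether's problem and Weyl groups]{Noether's problem for the alternating subgroups of Weyl groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

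\begin{document}

\begin{abstract}
Let $W$ be an irreducible Weyl group of type other than $E_8$. We prove that the quotient of its reflection representation by the subgroup of determinant one is rational over $\Q$, as are all its quadratic twists. This solves Noether's problem over $\Q$ for the simple group of order $25920$, for the groups $(\Z/2)^{n-1}\rtimes\Alt_n$, and for the alternating groups. It also yields Galois extensions of number fields with these groups and prescribed local behaviour. The main step uses Calogero--Moser duality to replace $W$ by the centraliser of its longest element. Type $F_4$ is treated in an appendix, and type $E_8$ is left open.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Noether's problem}

Let $k$ be a field and $G$ a finite group. Write $k(G)$ for the field of invariants of $G$ in $k(t_g : g\in G)$, where $G$ permutes the variables by translation.

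\begin{problem}[Noether]
Is $k(G)$ rational, that is, purely transcendental, over $k$?
\end{problem}

The original case is $k=\Q$. A positive answer there parametrises all Galois extensions with group $G$ in characteristic $0$, and it solves the inverse Galois problem for $G$ with prescribed local conditions \cite{Sal}. The answer depends on $k$. It is positive for all abelian groups over $\CC$, and negative for $\Z/47$ over $\Q$ \cite{Swa}.

\subsection{Alternating subgroups of Weyl groups}

Let $W$ be a Weyl group, $\h$ its reflection representation, and $\eps=\det:W\to\{\pm1\}$ the sign character. By Chevalley's theorem \cite{Che}, $\h/W$ is an affine space. The \emph{alternating subgroup} of $W$ is $W^+=\ker\eps$. Its quotient $\h/W^+$ is the double cover of that affine space obtained by extracting a square root of the discriminant
\[
\Delta=\delta^2,\qquad \delta=\prod_{\alpha>0}\alpha .
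\]
The discriminant has large degree, and Chevalley's theorem gives no information about the rationality of this cover.

In type $A_{n-1}$ the group $W^+$ is the alternating group $\Alt_n$. The cases $n\le4$ are classical, and $n=5$ is a theorem of Maeda \cite{Mae}. Plans \cite{Pla} used a construction of Mestre \cite{Mes} to reduce odd $n$ to $n-1$. The references \cite{JLY,CTS} record $n\geq6$ as open. We have not been able to confirm the present status of that case, and we claim no priority for type $A$.

In type $E_6$ the group $W^+$ is the simple group $\mathrm{PSp}_4(\mathbb{F}_3)$ of order $25920$. It has index two in the group of the $27$ lines on a cubic surface. If $k$ has characteristic $0$ and contains a primitive cube root of unity, then $k(W^+)$ is rational for classical reasons, because $\{\pm1\}\times W^+$ is the complex reflection group $G_{33}$ of \cite{ST}. That representation is not defined over $\Q$. In type $D_n$ we have $W^+=(\Z/2)^{n-1}\rtimes\Alt_n$. We know of no earlier solution over $\Q$ in type $E_6$, or in type $D_n$ for general even $n$, and of no formal reduction of these cases to type $A$.

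\subsection{Main results}

\begin{thmA}\label{thmA}
Let $W$ be a Weyl group with at least one irreducible factor not of type $E_8$. Let $k$ be a field of characteristic $0$ and let $d\in k^\times$. Then the field $k(\h)^W\bigl(\sqrt{d\Delta}\bigr)$ is rational over $k$. In particular $\h/W^+$ is rational over $\Q$.
\end{thmA}

\begin{corA}\label{corB}
The field $\Q(W^+)$ is rational for every irreducible Weyl group $W$ not of type $E_8$. In particular, Noether's problem over $\Q$ has a positive answer for $\mathrm{PSp}_4(\mathbb{F}_3)$, for $(\Z/2)^{n-1}\rtimes\Alt_n$, and for $\Alt_n$.
\end{corA}

Theorem~\ref{thmA} rests on the following statement, which holds in every type.

\begin{thmA}\label{thmC}
Let $W$ be a Weyl group, $w_0$ its longest element, and $C$ the centraliser of $w_0$ in $W$. For every field $k$ of characteristic $0$ there is a $k$-isomorphism
\[
k(\h)^W\;\cong\;k(\h)^C
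\]
which carries the square class of $\Delta$ to the square class of $\eps(w_0)\Delta$.
\end{thmA}

The freedom in the choice of $d$ gives the following arithmetic consequence. Write $\Gamma_k$ for the absolute Galois group of $k$, and $\chi_d:\Gamma_k\to\{\pm1\}$ for the character attached to $\sqrt d$.

\begin{corA}\label{corD}
Let $W$ be as in Theorem~\ref{thmA}, $k$ a number field, $d\in k^\times$, and $S$ a finite set of places of $k$. For $v\in S$ let $\rho_v:\Gamma_{k_v}\to W$ be a continuous homomorphism with $\eps\circ\rho_v=\chi_d$. Then there is a continuous homomorphism $\rho:\Gamma_k\to W$ such that $\eps\circ\rho=\chi_d$, the image of $\rho$ contains $W^+$, and $\rho|_{\Gamma_{k_v}}$ is conjugate to $\rho_v$ for all $v\in S$.
\end{corA}

\subsection{Strategy of the proof}

The Calogero--Moser space of $W$ parametrises representations of $W$ equipped with two commuting families of operators, $X$ and $Y$. Diagonalising either family identifies an open subset of this space with an open subset of $(\h\times\h)/W$. This symmetry goes back to Kazhdan, Kostant and Sternberg \cite{KKS} and Wilson \cite{Wil} in type $A$, and to Etingof and Ginzburg \cite{EG} in general.

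We compute one component of the fixed locus of the involution $(X,Y)\mapsto(X,-Y)$ in both charts.
\begin{enumerate}
\item[(i)] When $X$ is diagonal, the component is the locus of zero momentum, which is $\h/W$. When $Y$ is diagonal, it is $\h/C$.
\item[(ii)] A module on this component is isomorphic to its image under the involution, and exactly two of the isomorphisms have square one. This defines a double cover. In either chart it is the discriminant cover, up to a constant twist.
\end{enumerate}
This proves Theorem~\ref{thmC}. The group $C$ acts as a reflection group on the $(-1)$-eigenspace of $w_0$. In types $A$ and $E_6$ the character $\eps$ is trivial on a whole conjugacy class of these reflections, so the double cover becomes very simple.

For signed permutations of even rank we have $w_0=-1$, and Theorem~\ref{thmC} gives nothing. There we argue in the same way with the matrices of Ruijsenaars' trigonometric duality \cite{Rui}.

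Fixed loci in Calogero--Moser spaces, for automorphisms coming from the normaliser of $W$, have been related to centralisers of regular elements by Bonnaf\'e \cite{Bon}. The skew matrix $\bigl(1/(x_i-x_j)\bigr)$, which underlies our operators $Y$ in type $A$, is also the basis of Mestre's construction \cite{Mes}. We prove everything that we need about these operators.

\begin{remark}
In type $E_8$ we have $w_0=-1$ and $\eps(w_0)=1$, and none of our arguments applies. We do not know whether $\h/W(E_8)^+$ is rational, even over $\CC$.
\end{remark}

\subsection{Organisation of the paper}

Section~\ref{sec:prelim} collects facts on invariant fields and on Calogero--Moser modules. In Section~\ref{sec:main} we prove two lemmas (\S\ref{ss:lemmas}), deduce Theorem~\ref{thmC} (\S\ref{ss:duality}), treat signed permutations (\S\ref{ss:signed}), and prove Theorem~\ref{thmA} and Corollary~\ref{corB} (\S\ref{ss:proofs}). Corollary~\ref{corD} is proved in Section~\ref{sec:galois}. Appendix~\ref{app:F4} contains the computation in type $F_4$.

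\subsection*{Conventions}

All fields have characteristic $0$. Representations are defined over $\Q$ unless stated otherwise, and we use the same letter after extension of scalars. For non-zero elements of a field, $a\equiv b$ means that $a/b$ is a square in that field.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

Fix a reduced root system spanning $\h$, with Weyl group $W$, and a positive definite invariant form $(\,,)$ defined over $\Q$. We identify $\h$ with its dual. Put $\alpha^\vee=2\alpha/(\alpha,\alpha)$, so that $s_\alpha v=v-(\alpha,v)\alpha^\vee$. Sums over $\alpha$ run over the positive roots.

A vector $x$ is \emph{regular} if $\delta(x)\ne0$. Its stabiliser in $W$ is then trivial. We write $\h=\h^-\oplus\h^+$ for the decomposition into the $(-1)$- and $(+1)$-eigenspaces of $w_0$. The space $\h^-$ contains a regular vector, namely the sum of the positive roots. Hence $C$ acts faithfully on $\h^-$.

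\subsection{Invariant fields}

We use three standard facts.
\begin{enumerate}
\item[(F1)] If $L$ is a subfield of an algebraically closed field $\Omega$, then the fixed field of $\operatorname{Aut}(\Omega/L)$ is $L$.
\item[(F2)] (Chevalley \cite{Che}.) The invariants of a finite linear group generated by reflections form a polynomial ring on homogeneous generators.
\item[(F3)] (The no-name lemma, see \cite{CTS}.) If $V=V_1\oplus V_2$ is a representation of a finite group $G$ and $V_1$ is faithful, then $k(V)^G$ is rational over $k(V_1)^G$.
\end{enumerate}

Let $V$ be a faithful representation of a finite group $G$, and let $\chi:G\to\{\pm1\}$ be a non-trivial character. There is a non-zero $h\in\Q(V)$ with $gh=\chi(g)h$ for all $g\in G$. The square class of $h^2$ in $\Q(V)^G$ does not depend on the choice of $h$.

\begin{definition}
The triple $(G,V,\chi)$ is \emph{good} if $k(V)^G\bigl(\sqrt{dh^2}\bigr)$ is rational over $k$ for every field $k$ and every $d\in k^\times$.
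\end{definition}

Thus Theorem~\ref{thmA} says that $(W,\h,\eps)$ is good.

\begin{lemma}\label{lem:noname}
If $V_1\subset V$ is a faithful subrepresentation and $(G,V_1,\chi)$ is good, then $(G,V,\chi)$ is good.
\end{lemma}

\begin{proof}
Choose a $G$-stable complement to $V_1$, take $h$ in $\Q(V_1)$, and apply (F3).
\end{proof}

\subsection{Calogero--Moser modules}

In this subsection scalars lie in an algebraically closed field $\Omega$. The objects defined below are modules over the rational Cherednik algebra at $t=0$, and the two lemmas are well known \cite{EG}.

\begin{definition}
A \emph{CM module} is a representation $M$ of $W$ over $\Omega$ of dimension $|W|$, together with linear maps $\xi\mapsto X_\xi$ and $\xi\mapsto Y_\xi$ from $\h$ to $\operatorname{End}(M)$ such that
\begin{gather}
wX_\xi w^{-1}=X_{w\xi},\qquad wY_\xi w^{-1}=Y_{w\xi},\qquad [X_\xi,X_\eta]=[Y_\xi,Y_\eta]=0,\notag\\
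[X_\xi,Y_\eta]=\sum_\alpha(\alpha^\vee,\xi)(\alpha,\eta)\,s_\alpha.\label{eq:CM}
\end{gather}
A vector $x\in\h$ is an \emph{eigenvalue of $X$} if some non-zero $e\in M$ satisfies $X_\xi e=(\xi,x)e$ for all $\xi$. Eigenvalues of $Y$ are defined in the same way.
\end{definition}

For $x$ regular and $p\in\h$, let $M(x,p)$ be the regular representation, with basis $e_w=we_1$, equipped with the operators
\begin{equation}\label{eq:M}
X_\xi e_w=(\xi,wx)\,e_w,\qquad
Y_\xi e_w=(\xi,wp)\,e_w-\sum_\alpha\frac{(\alpha,\xi)}{(\alpha,wx)}\,e_{s_\alpha w}.
\end{equation}
The $Y_\xi$ are classical limits of Dunkl's operators \cite{Dun}. For $y$ regular and $q\in\h$, let $N(y,q)$ be the regular representation, with basis $f_w=wf_1$, equipped with
\begin{equation}\label{eq:N}
Y_\xi f_w=(\xi,wy)\,f_w,\qquad
X_\xi f_w=(\xi,wq)\,f_w+\sum_\alpha\frac{(\alpha,\xi)}{(\alpha,wy)}\,f_{s_\alpha w}.
\end{equation}

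The right side of \eqref{eq:CM} is symmetric in $\xi$ and $\eta$. Hence the substitution $(X,Y)\mapsto(-Y,X)$ preserves the class of CM modules. It takes $M(y,-q)$ to $N(y,q)$. It therefore suffices to prove the next two lemmas for the modules $M(x,p)$.

\begin{lemma}\label{lem:exist}
$M(x,p)$ and $N(y,q)$ are CM modules.
\end{lemma}

\begin{proof}
Equivariance holds because the summands in \eqref{eq:M} are unchanged by $\alpha\mapsto-\alpha$. Relation \eqref{eq:CM} follows from
\[
(\xi,s_\alpha wx)-(\xi,wx)=-(\alpha^\vee,\xi)(\alpha,wx).
\]
It remains to show that the $Y_\xi$ commute. Equivariance gives $[s_\alpha,Y_\eta]=-(\alpha,\eta)Y_{\alpha^\vee}s_\alpha$. Hence
\[
[[X_\zeta,Y_\xi],Y_\eta]=-\sum_\alpha(\alpha^\vee,\zeta)(\alpha,\xi)(\alpha,\eta)\,Y_{\alpha^\vee}s_\alpha
\]
is symmetric in $\xi$ and $\eta$. By the Jacobi identity, $[Y_\xi,Y_\eta]$ commutes with every $X_\zeta$. The vectors $wx$ are distinct, so $[Y_\xi,Y_\eta]$ is diagonal in the basis $(e_w)$. The diagonal entries of $Y_\xi Y_\eta$ are
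\[
(\xi,wp)(\eta,wp)-\sum_\alpha\frac{(\alpha,\xi)(\alpha,\eta)}{(\alpha,wx)^2}.
\]
These are symmetric in $\xi$ and $\eta$, so $[Y_\xi,Y_\eta]=0$.
\end{proof}

\begin{lemma}\label{lem:charts}
A CM module in which $X$ has a regular eigenvalue $x$ is isomorphic to $M(x,p)$ for a unique $p$. The endomorphisms of $M(x,p)$ are scalars, and $M(x,p)\cong M(x',p')$ if and only if $(x',p')=(wx,wp)$ for some $w\in W$. The same statements hold for $Y$ and the modules $N(y,q)$.
\end{lemma}

\begin{proof}
Let $e$ be an eigenvector with eigenvalue $x$. The vectors $we$ have the distinct eigenvalues $wx$, so they form a basis, and $e$ is unique up to a scalar. Write $Y_\eta e=\sum_w b_w(\eta)\,we$. Applying \eqref{eq:CM} to $e$ gives
\[
\sum_w b_w(\eta)\,(\xi,wx-x)\,we=\sum_\alpha(\alpha^\vee,\xi)(\alpha,\eta)\,s_\alpha e .
\]
Thus $b_{s_\alpha}(\eta)=-(\alpha,\eta)/(\alpha,x)$, and $b_w=0$ if $w$ is neither $1$ nor a reflection. The linear form $b_1$ equals $(\,\cdot\,,p)$ for a unique $p$. By equivariance the module is $M(x,p)$.

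Starting from the eigenvector $we$ instead gives the pair $(wx,wp)$, and there are no other eigenvalues. Finally, an endomorphism preserves the line through $e$ and commutes with $W$, so it is a scalar.
\end{proof}

\section{Rationality}\label{sec:main}

\subsection{Lemmas}\label{ss:lemmas}

A \emph{reversal} of a CM module is an invertible linear operator $J$ such that
\[
JX_\xi=X_\xi J,\qquad JY_\xi=-Y_\xi J,\qquad Jw=\eps(w)\,wJ
\]
for all $\xi\in\h$ and $w\in W$.

\begin{lemma}\label{lem:reversal}
\leavevmode
\begin{enumerate}
\item The operator $J^0e_w=\eps(w)e_w$ is a reversal of $M(x,0)$, and its square is the identity.
\item Suppose that $N(y,q)$ has a reversal $J$. Then there is a unique $u\in W$ with $uy=-y$. It is conjugate to $w_0$ and satisfies $uq=q$. Moreover there is $\lambda\in\Omega^\times$ such that
\[
Jf_w=\lambda\,\eps(w)f_{wu}\quad\text{for all }w\in W,\qquad J^2=\lambda^2\eps(u).
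\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is immediate from \eqref{eq:M}.

For (2), note that $Jf_1$ is an eigenvector of $Y$ with eigenvalue $-y$. So $Jf_1=\lambda f_u$ for some $\lambda\ne0$ and some $u$ with $uy=-y$. As $y$ is regular, $u$ is unique and $u^2=1$. The formulas for $Jf_w$ and $J^2$ follow from $Jw=\eps(w)wJ$. By \eqref{eq:N},
\begin{align*}
JX_\xi f_1&=\lambda\Bigl((\xi,q)f_u-\sum_\alpha\frac{(\alpha,\xi)}{(\alpha,y)}f_{s_\alpha u}\Bigr),\\
X_\xi Jf_1&=\lambda\Bigl((\xi,uq)f_u+\sum_\alpha\frac{(\alpha,\xi)}{(\alpha,uy)}f_{s_\alpha u}\Bigr).
\end{align*}
Comparing the coefficients of $f_u$ gives $uq=q$.

The $(-1)$-eigenspace of $u$ is defined over $\Q$ and lies in no root hyperplane. It therefore contains a regular vector defined over $\Q$. After conjugating $u$, we may assume that this vector is dominant. Then $u$ maps the dominant chamber to its negative, so $u=w_0$.
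\end{proof}

\begin{lemma}\label{lem:regular}
If $x$ is real and regular, then $Y$ has a regular eigenvalue on the complex module $M(x,0)$. Consequently, for any field $k$, the same holds when $x$ is the generic point of $\h$ over $k$.
\end{lemma}

\begin{proof}
Let $x$ and $\xi$ be real. Since $(\alpha,s_\alpha wx)=-(\alpha,wx)$, the matrix of $Y_\xi$ in the basis $(e_w)$ is real and skew-symmetric. Hence the commuting operators $Y_\xi$ are simultaneously diagonalisable over $\CC$. Let $\pi_y$ be the projector onto the joint eigenspace with eigenvalue $y$. Then
\[
w\pi_yw^{-1}=\pi_{wy},\qquad Y_\xi\pi_y=\pi_yY_\xi=(\xi,y)\,\pi_y .
\]

The vector $v=\sum_w e_w$ is non-zero and $W$-invariant. Choose $y$ with $\pi_yv\ne0$. We have $\pi_y[X_\xi,Y_\xi]\pi_y=0$ and $s_\alpha\pi_yv=\pi_{s_\alpha y}v$. So \eqref{eq:CM} gives
\[
\sum_{\alpha:\,(\alpha,y)=0}(\alpha^\vee,\xi)(\alpha,\xi)\;\pi_yv=0
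\]
for every real $\xi$. Each coefficient $(\alpha^\vee,\xi)(\alpha,\xi)$ is non-negative, and it is positive when $\xi$ is regular. The sum is therefore empty, which means that $y$ is regular.

The eigenvalues of $Y$ are permuted by $W$, and there are at most $|W|$ of them. So if one is regular, all are. This happens exactly when $\det\prod_\alpha Y_\alpha\ne0$. That determinant is a rational function of $x$ with coefficients in $\Q$, and we have just shown that it is not identically zero.
\end{proof}

\subsection{Passing to the centraliser of the longest element}\label{ss:duality}

\begin{proof}[Proof of Theorem~\ref{thmC}]
Let $\Omega$ be an algebraic closure of $k(\h)$. For $z\in\h(\Omega)$, write $z=y+q$ with $y\in\h^-$ and $q\in\h^+$. Call a pair $(x,z)$ of vectors in $\h(\Omega)$ \emph{matched} if $x$ and $y$ are regular and $M(x,0)\cong N(y,q)$. The formulas \eqref{eq:M} and \eqref{eq:N} are defined over $\Q$, so $\operatorname{Aut}(\Omega/k)$ permutes the matched pairs.

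\smallskip
\emph{Step 1: if $(x,z)$ and $(x',z')$ are matched, then $x'\in Wx$ if and only if $z'\in Cz$.}

By Lemma~\ref{lem:charts}, $x'\in Wx$ if and only if $(y',q')=(wy,wq)$ for some $w\in W$. For such a $w$, both $w_0$ and $ww_0w^{-1}$ send the regular vector $y'$ to $-y'$. They are therefore equal, so $w\in C$ and $z'=wz$. Conversely, $C$ preserves $\h^-$ and $\h^+$, so $z'=cz$ with $c\in C$ implies $(y',q')=(cy,cq)$.

\smallskip
\emph{Step 2: the isomorphism.}

Let $x\in\h(\Omega)$ be the generic point. By Lemmas~\ref{lem:regular} and~\ref{lem:charts}, we have $M(x,0)\cong N(y,q)$ for some regular $y$ and some $q$. This module has a reversal by Lemma~\ref{lem:reversal}(1). By Lemma~\ref{lem:reversal}(2), we may replace $(y,q)$ by a $W$-translate so that $y\in\h^-$ and $q\in\h^+$. With $z=y+q$, the pair $(x,z)$ is matched.

Let $K\subset\Omega$ be the field generated over $k$ by the values of $k[\h]^W$ at $x$, so that $K=k(\h)^W$. Let $K'\subset\Omega$ be the field generated over $k$ by the values of $k[\h]^C$ at $z$. The invariants of a finite group separate its orbits. So for $\tau\in\operatorname{Aut}(\Omega/k)$, Step~1 gives
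\[
\tau|_K=\mathrm{id}\iff\tau x\in Wx\iff\tau z\in Cz\iff\tau|_{K'}=\mathrm{id}.
\]
By (F1), $K=K'$. In particular $K'$ has transcendence degree $\dim\h$ over $k$. Hence the coordinates of $z$ are algebraically independent over $k$, and evaluation at $z$ is an isomorphism from $k(\h)^C$ onto $K$.

\smallskip
\emph{Step 3: the discriminants.}

For any matched pair $(x,z)$, choose an isomorphism $M(x,0)\cong N(y,q)$ and use it to transport $J^0$ to $N(y,q)$. The isomorphism is unique up to a scalar, so the resulting reversal $J$ does not depend on it. By Lemma~\ref{lem:reversal}(2) there is a scalar $\lambda(x,z)$ with
\[
Jf_w=\lambda(x,z)\,\eps(w)f_{ww_0},\qquad \lambda(x,z)^2=\eps(w_0).
\]
The construction commutes with $\operatorname{Aut}(\Omega/k)$.

Let $w\in W$ and $c\in C$. The isomorphism $M(wx,0)\to M(x,0)$ with $e_1\mapsto e_w$ carries $J^0$ to $\eps(w)J^0$. The isomorphism $N(cy,cq)\to N(y,q)$ sends $f_1$ to $f_c$, and
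\[
Jf_c=\lambda(x,z)\,\eps(c)\,w_0f_c
\]
because $c$ commutes with $w_0$. Therefore
\[
\lambda(wx,cz)=\eps(w)\,\eps(c)\,\lambda(x,z).
\]
It follows that $\theta(x,z)=\lambda(x,z)\,\delta(x)\,\delta(z)$ is unchanged when $(x,z)$ is replaced by $(wx,cz)$.

Now take the pair $(x,z)$ of Step~2. An automorphism $\tau$ of $\Omega$ over $K$ sends it to a pair of the form $(wx,cz)$, so $\tau$ fixes $\theta(x,z)$. By (F1), $\theta(x,z)$ lies in $K$. It is non-zero because $x$ and $z$ are both generic. The identity
\[
\theta(x,z)^2=\eps(w_0)\,\Delta(x)\,\Delta(z)
\]
shows that $\Delta(x)\equiv\eps(w_0)\Delta(z)$ in $K$.
\end{proof}

\subsection{Signed permutations of even rank}\label{ss:signed}

Let $n=2m$, and let $B$ be the group of signed permutations of $x_1,\dots,x_n$. Put
\[
K=k(x_1,\dots,x_n)^B,\qquad P=\prod_i x_i,\qquad V=\prod_{i<j}(x_i^2-x_j^2).
\]
Under $B$, the polynomial $P$ transforms by the product of the signs, $V$ by the sign of the permutation, and $PV$ by the determinant.

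\begin{proposition}\label{prop:signed}
There are a monic polynomial $g\in K[T]$ of degree $m$ and elements $\mu_0,\dots,\mu_{m-1}\in K$ with the following properties.
\begin{enumerate}
\item The $m$ non-leading coefficients of $g$ and the $\mu_j$ are algebraically independent generators of $K$ over $k$.
\item In $K$ we have $(PV)^2\equiv g(0)$ and $V^2\equiv g(\tfrac14)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $v$ be the column vector $(x_i)$, let $S=\operatorname{diag}(x_i^2)$, and let $Z$ be the skew-symmetric matrix with
\[
Z_{ij}=\frac{x_ix_j}{x_i^2-x_j^2}\qquad(i\neq j).
\]
Then
\begin{equation}\label{eq:rankone}
SZ-ZS+S=vv^{\mathsf T}.
\end{equation}
Substituting $\gamma x$ for $x$, with $\gamma\in B$, replaces $(v,S,Z)$ by $(\gamma v,\gamma S\gamma^{\mathsf T},\gamma Z\gamma^{\mathsf T})$. Hence the formulas
\[
g(t^2)=\det(t-Z),\qquad \mu_j=v^{\mathsf T}Z^{2j}v
\]
define $g\in K[T]$ and $\mu_j\in K$.

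The non-leading coefficients of $g$ are algebraically independent. To see this, put $x_{2i-1}=s^i$ and $x_{2i}=r_is^i$, and let $s\to0$. The matrix $Z$ becomes block diagonal, and $g$ becomes
\[
\prod_{i=1}^m\Bigl(T+\frac{r_i^2}{(1-r_i^2)^2}\Bigr).
\]
These polynomials are Zariski dense among monic polynomials of degree $m$.

Let $\Omega$ be an algebraic closure of $k(x_1,\dots,x_n)$. Write the eigenvalues of $Z$ as $z_a$, with $a\in\{\pm1,\dots,\pm m\}$ and $z_{-a}=-z_a$. By the previous paragraph $z_1,\dots,z_m$ are algebraically independent. In particular the $z_a$ are distinct, and no two of them differ by $1$.

Let $\pi_a$ be the spectral projectors of $Z$, and put $c_a=v^{\mathsf T}\pi_av$. Since $Z$ is skew, $\pi_a^{\mathsf T}=\pi_{-a}$, and so $c_{-a}=c_a$. In an eigenbasis of $Z$, let $v_a$ and $v^*_a$ be the coordinates of the vector $v$ and of the covector $v^{\mathsf T}$. Then $v_av_a^*=c_a$, and \eqref{eq:rankone} reads
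\[
(1+z_b-z_a)\,S_{ab}=v_av^*_b .
\]
It follows that $S$ has the same characteristic polynomial as the matrix
\begin{equation}\label{eq:cauchy}
\Bigl(\frac{c_a}{1+z_b-z_a}\Bigr)_{a,b}.
\end{equation}

(1) Let $K'\subset K$ be the field generated over $k$ by the coefficients of $g$ and the $\mu_j$. The Vandermonde system
\[
\mu_j=2\sum_{i=1}^m c_i\,z_i^{2j}\qquad(0\le j<m)
\]
determines the $c_i$. So an automorphism of $\Omega$ over $K'$ permutes the $z_a$, and it permutes the $c_a$ in the same way. It therefore fixes the characteristic polynomial of \eqref{eq:cauchy}. By (F1) the coefficients of that polynomial lie in $K'$. They generate $K$, so $K'=K$. Since $K$ has transcendence degree $2m$, this proves (1).

(2) We have $g(0)=\det Z=\operatorname{Pf}(Z)^2$. Under $B$ the Pfaffian transforms by the determinant, as does $PV$. Hence $(PV)^2\equiv g(0)$.

Put $\varphi(t)=t^2/(t^2-1)$. Applying Cauchy's determinant formula to \eqref{eq:cauchy} gives
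\[
P^2=\det S=\prod_a c_a\prod_{a<b}\varphi(z_a-z_b)
=\Bigl(\prod_i c_i\prod_{i<j}\varphi(z_i-z_j)\,\varphi(z_i+z_j)\Bigr)^2\prod_i\varphi(2z_i),
\]
where $i$ and $j$ run from $1$ to $m$. The expression in large brackets is fixed by $\operatorname{Aut}(\Omega/K)$, so it lies in $K$. The last product equals $g(0)/g(\tfrac14)$. Thus $P^2\equiv g(0)\,g(\tfrac14)$, and consequently $V^2\equiv g(\tfrac14)$.
\end{proof}

\subsection{Proofs of the main theorems}\label{ss:proofs}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Suppose that $W=W_1\times W_2$ and that the theorem holds for $W_1$. Apply it over the field $k(\h_2)^{W_2}$, which is rational by (F2), with the constant $d\Delta_2$. This gives the theorem for $W$. We may therefore assume that $W$ is irreducible and not of type $E_8$.

Theorem~\ref{thmC} and Lemma~\ref{lem:noname} give the implication
\begin{equation}\label{eq:reduce}
(C,\h^-,\eps|_C)\text{ is good}\quad\Longrightarrow\quad(W,\h,\eps)\text{ is good},
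\end{equation}
since the factor $\eps(w_0)$ is absorbed by the arbitrary constant $d$. We take the description of $w_0$ in each type from \cite{Bou}.

\smallskip
\emph{Type $A_{n-1}$.} Here $w_0$ is the permutation $i\mapsto n+1-i$. With $m=\lfloor n/2\rfloor$, the first $m$ coordinates $y_1,\dots,y_m$ are coordinates on $\h^-$. The group $C$ acts on them as the full group of signed permutations.

Changing the sign of one $y_i$ is a transposition in $\Sym_n$, while exchanging two of the $y_i$ is a product of two transpositions. So $h=y_1\cdots y_m$ transforms by $\eps|_C$. The field $k(\h^-)^C$ is freely generated by the elementary symmetric functions of the $y_i^2$, and the last of these is $h^2$. Adjoining $\sqrt{dh^2}$ therefore gives a rational field. Now apply \eqref{eq:reduce}.

\smallskip
\emph{Type $E_6$.} The map $-w_0$ is the non-trivial automorphism of the Dynkin diagram. Its fixed space is $\h^-$, and the subgroup of $W$ that it fixes is $C$. By \cite[Chapter 13]{Car}, the group $C$ acts on $\h^-$ as the Weyl group of type $F_4$. In the numbering of \cite{Bou}, its simple reflections are
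\[
s_2,\qquad s_4,\qquad s_3s_5,\qquad s_1s_6,
\]
and the products of consecutive terms of this list have orders $3,4,3$.

Let $N$ be the normal subgroup of $C$ generated by the last two reflections. The Coxeter presentation shows that $C/N\cong\Sym_3$, generated by the images of $s_2$ and $s_4$. The character $\eps$ takes the values $-1,-1,1,1$ on the list above. So $\eps|_C$ is the sign character of $C/N$.

The group $N$ is generated by reflections of $\h^-$, so $\Q[\h^-]^N$ is a graded polynomial ring by (F2). By complete reducibility, we can choose its generators to span a representation of $C/N$. Hence $\h^-/N$ is equivariantly isomorphic to a linear representation $R$ of $\Sym_3$, and $R$ is faithful by Galois theory.

A faithful representation of $\Sym_3$ contains the reflection representation of type $A_2$. By the case $A_2$ and Lemma~\ref{lem:noname}, the triple $(\Sym_3,R,\mathrm{sgn})$ is good. This says exactly that $(C,\h^-,\eps|_C)$ is good. Now apply \eqref{eq:reduce}.

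\smallskip
\emph{Types $E_7$, $B_n$ and $C_n$ with $n$ odd.} Here $w_0=-1$ and $\eps(w_0)=-1$. So the degrees of $W$ are even and the number of positive roots is odd. Take the invariant quadratic form $Q$ as one of the basic invariants, and divide the others by powers of $Q$. This gives $k(\h)^W=K_0(Q)$, where $K_0$ is the field of invariants of degree zero and is rational over $k$. We have $\Delta\equiv\Delta_0Q$ for some $\Delta_0\in K_0$. The field in question is $K_0(\sqrt{d\Delta_0Q})$, which is rational.

\smallskip
\emph{Types $B_n$ and $C_n$ with $n$ even.} By Proposition~\ref{prop:signed}, the field in question is $K\bigl(\sqrt{d\,g(0)}\bigr)$. It is rational because $g(0)$ belongs to a set of free generators of $K$.

\smallskip
\emph{Type $D_n$ with $n=2m\geq4$.} Here $k(\h)^W=K(P)$ and $\Delta\equiv V^2$. By Proposition~\ref{prop:signed}(2), the field in question is
\[
K\Bigl(\sqrt{d\,g(0)},\ \sqrt{d\,g(\tfrac14)}\Bigr).
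\]
Since $m\ge2$, the values $g(0)$ and $g(\frac14)$ form part of an affine coordinate system on the space of monic polynomials of degree $m$. So this field is rational, by Proposition~\ref{prop:signed}(1).

\smallskip
\emph{Type $D_n$ with $n$ odd.} Here $w_0=\operatorname{diag}(-1,\dots,-1,1)$. The group $C$ acts on $\h^-$ as the full group of signed permutations of the first $n-1$ coordinates, and $\eps|_C$ is the sign of the permutation. Apply Proposition~\ref{prop:signed} in rank $n-1$. The field $K(\sqrt{dV^2})=K\bigl(\sqrt{d\,g(\frac14)}\bigr)$ is rational, so \eqref{eq:reduce} applies.

\smallskip
\emph{Type $G_2$.} Let $Q$ and $f$ be basic invariants of degrees $2$ and $6$. Let $\delta_1$ and $\delta_2$ be the products of the long and of the short positive roots. The invariants $\delta_1^2$ and $\delta_2^2$ are non-proportional linear combinations of $Q^3$ and $f$. So $t=\delta_1^2/\delta_2^2$ is a fractional linear function of $f/Q^3$, and $k(\h)^W=k(Q,t)$. Since $\Delta\equiv t$, the field in question is $k(Q,\sqrt{dt})$.

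\smallskip
\emph{Type $F_4$.} This is Proposition~\ref{prop:F4}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corB}]
In rank $1$ the group $W^+$ is trivial. In rank $2$ it is a group of rotations of order $3$, $4$ or $6$, and it acts irreducibly on $\h$ over $\Q$. In rank $r\geq3$ a reflection has trace $r-2\ne0$. Hence $\h\not\cong\h\otimes\eps$, and $\h$ remains absolutely irreducible on $W^+$.

Thus in rank at least $2$, the faithful representation $\h$ is a direct summand of the regular representation of $W^+$ over $\Q$. By (F3), $\Q(W^+)$ is rational over $\Q(\h)^{W^+}=\Q(\h)^W(\sqrt\Delta)$. The latter field is rational by Theorem~\ref{thmA}.
\end{proof}

\section{Galois extensions with prescribed local behaviour}\label{sec:galois}

The deduction of Corollary~\ref{corD} from rationality follows the usual pattern (compare \cite{Sal}).

\begin{proof}[Proof of Corollary~\ref{corD}]
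Let $\h^{\mathrm{reg}}\subset\h$ be the set of regular vectors, and let $U$ be the double cover of $\h^{\mathrm{reg}}/W$ given by $t^2=d\Delta$. It is smooth, and it is $k$-rational by Theorem~\ref{thmA}. Pull back the $W$-torsor $\h^{\mathrm{reg}}\to\h^{\mathrm{reg}}/W$ to a $W$-torsor $\widetilde U\to U$.

On $\widetilde U$ the function $t/\delta$ has square $d$, so
\[
\widetilde U\cong\h^{\mathrm{reg}}\times\operatorname{Spec}k[s]/(s^2-d).
\]
Its geometric components have stabiliser $W^+$. For a field $E\supset k$ and a point of $U(E)$, the fibre of $\widetilde U$ defines a conjugacy class of homomorphisms $\rho:\Gamma_E\to W$ with $\eps\circ\rho=\chi_d$.

Conversely, let $\rho$ be such a homomorphism. By Hilbert's Theorem~90, the twist of $\h_E$ by $\rho$ is an affine space, so it has a regular $E$-point. Hence $\rho$ is the fibre over an $E$-point of $\h^{\mathrm{reg}}/W$. The condition $\eps\circ\rho=\chi_d$ says that $d\Delta$ is a square at this point, so the point lifts to $U(E)$.

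For each $v\in S$ we thus obtain a point of $U(k_v)$ with fibre $\rho_v$. By Krasner's lemma, the same holds for all points in a $v$-adic neighbourhood. Since $U$ is smooth and rational, Hilbert's irreducibility theorem with weak approximation \cite{Eke} gives a $k$-point in all these neighbourhoods over which each connected component of $\widetilde U$ has a connected fibre. The corresponding homomorphism $\rho$ has the required properties.
\end{proof}

\appendix

\section{Type $F_4$}\label{app:F4}

\begin{proposition}\label{prop:F4}
If $W$ is of type $F_4$, then $(W,\h,\eps)$ is good.
\end{proposition}

\begin{proof}
The long roots are the forms $\pm x_i\pm x_j$. The short roots are the forms $\pm x_i$ and $\frac12(\pm x_1\pm x_2\pm x_3\pm x_4)$. The group $B$ of signed permutations has index $3$ in $W$. Together with the reflection $\sigma:x_i\mapsto x_i-\frac12\sum_jx_j$, it generates $W$.

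\smallskip
\emph{Step 1: the invariants.}

Let $e_1,\dots,e_4$ be the elementary symmetric functions of the $x_i^2$. Put $P=x_1x_2x_3x_4$ and $A=e_2-\frac14e_1^2$. Expanding the product gives $\sigma P=\frac14A+\frac12P$. Since $\sigma^2=1$, it follows that $\sigma A=3P-\frac12A$. Hence $\sigma$ permutes $A$, $3P-\frac12A$ and $-3P-\frac12A$. So
\[
u=A^2+12P^2,\qquad v=A^3-36AP^2
\]
are $W$-invariant. The sum of the sixth powers of the positive long roots is $6e_1^3+12e_1e_2-72e_3$, so $a=e_3-\frac16e_1A$ is invariant too.

We have $k(\h)^B=k(e_1,a,u,A)$ and $4A^3-3uA=v$. Comparing degrees gives $k(\h)^W=k(e_1,a,u,v)$.

As polynomials in the $x_i^2$, the invariants $a,u,v,\Delta$ are homogeneous of degrees $3,4,6,24$. Dividing by the corresponding powers of $e_1/2$ splits off the free variable $e_1$ and preserves the square class of $\Delta$. We may therefore set $e_1=2$, so that
\[
e_2=A+1,\qquad e_3=a+\tfrac13A,\qquad e_4=P^2 .
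\]
We must show that $L=k(a,u,v)(\sqrt{d\Delta})$, which has transcendence degree $3$, is rational.

\smallskip
\emph{Step 2: the discriminant.}

The product of the positive short roots is a rational multiple of $P(A^2-4P^2)$, and
\[
u^3-v^2=108\,P^2(A^2-4P^2)^2 .
\]
The square of the product of the positive long roots is the discriminant of the quartic with roots $x_i^2$. It equals $\frac4{27}(u'^3-v'^2)$, where
\begin{align*}
u'&=12e_4-3e_1e_3+e_2^2=u+1-6a,\\
2v'&=72e_2e_4+9e_1e_2e_3-27e_3^2-27e_1^2e_4-2e_2^3=-2v-3u+18a-27a^2-2 .
\end{align*}
Thus $\Delta\equiv(u^3-v^2)(u'^3-v'^2)$. Eliminating $a$ gives
\begin{equation}\label{eq:F4}
8(v+v')+6(u+u')+3(u-u')^2=1 .
\end{equation}

\smallskip
\emph{Step 3: a singular cubic surface.}

Put $r=v/u$ and $r'=v'/u'$, so that $\Delta\equiv(u-r^2)/(u'-r'^2)$. Then $L$ is obtained by adjoining an element $\lambda$ with
\[
u-r^2=\mu\,(u'-r'^2),\qquad \mu=d\lambda^2 .
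\]
We have $\mu\ne1$, because $\Delta$ is not a square in $k(\h)^W$. Put
\[
\nu=\frac{\mu+1}{\mu-1},\qquad s=r+r',\qquad t=r-r',\qquad b=u-u' .
\]
Then $u'-r'^2=(b-st)/(\mu-1)$, and so $L=k(\lambda,s,t,b)$. Relation \eqref{eq:F4} becomes
\[
2s^3+6st^2+3s^2+3t^2-1+(b-st)(4\nu s+4t+6\nu)+3b^2=0 .
\]
The left side and its three partial derivatives vanish at $(s,t,b)=(-1,\nu,-\nu)$. In the variables $s_1=s+1$, $t_1=t-\nu$, $b_1=b+\nu$, the relation therefore takes the form
\[
G_2(s_1,t_1,b_1)+2s_1\bigl(s_1^2-2\nu s_1t_1+t_1^2\bigr)=0 .
\]
Here $G_2$ is a quadratic form over $k(\lambda)$ in which $b_1^2$ has coefficient $3$.

If $s_1=0$, then $b_1$ is algebraic over $k(\lambda,t_1)$, which is impossible because $L$ has transcendence degree $3$. So we may put $\tau=t_1/s_1$ and $\beta=b_1/s_1$, and we obtain
\[
G_2(1,\tau,\beta)+2s_1\,(1-2\nu\tau+\tau^2)=0 .
\]
If $1-2\nu\tau+\tau^2=0$, then $\tau$ and $\beta$ are both algebraic over $k(\lambda)$, which is impossible for the same reason. Hence $s_1\in k(\lambda,\tau,\beta)$. So $L=k(\lambda,\tau,\beta)$, and $L$ is rational.
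\end{proof}

\end{document}
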